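\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Tm}{Theorem}[section]
\newtheorem{La}[Tm]{Lemma}
\newtheorem{Pn}[Tm]{Proposition}
\newtheorem{Dn}[Tm]{Definition}
\newtheorem{Ee}[Tm]{Example}
\def\BC{{\mathbb C}}
\def\BR{{\mathbb R}}
\def\BZ{{\mathbb Z}}
\def\CT{{\mathcal T}}
\def\CW{{\mathcal W}}
\def\CE{{\mathcal E}}
\def\CL{{\mathcal L}}
\def\CD{{\mathcal D}}
\def\CN{{\mathcal N}}
\def\ve{\varepsilon}
\def\ka{\kappa}
\def\ga{\gamma}
\def\ze{\zeta}
\def\pa{\partial}
\def\Om{\Omega}
\def\la{\langle}
\def\ra{\rangle}
\def\tr{\operatorname{tr}}
\def\im{\operatorname{Im}}
\def\re{\operatorname{Re}}

\title{Skew selfadjoint canonical systems and the Rayleigh law for
modulational instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The focusing nonlinear Schr\"odinger equation on a long circle is started
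from a plane wave perturbed by weak Gaussian noise. It is proved that the long
time distribution of the solution at any point tends to the standard complex
Gaussian law as the circle grows and the noise decreases. This is the Rayleigh
law observed numerically by Agafontsev and Zakharov. The main tools are a
determinant formula for mean values of the Weyl functions of the associated
skew selfadjoint canonical system, and the maximum principle.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The subject of this paper is the focusing nonlinear Schr\"odinger (NLS)
equation on a circle,
\begin{equation}\label{nls}
iq_t+q_{xx}+2|q|^2q=0,\qquad q(x+L,t)=q(x,t).
\end{equation}
Its solution $e^{2it}$ is unstable. We perturb it by noise and take the
initial datum
\begin{equation}\label{noise}
q_0(x)=1+\frac{\ve}{\sqrt L}\sum_{n\in\BZ}\alpha(k_n)\,\eta_n\,e^{ik_nx},
\qquad k_n=\frac{2\pi n}{L}.
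\end{equation}
Here the $\eta_n$ are independent standard complex Gaussian variables, and
$\alpha$ is a fixed continuous function that decays faster than any power and
satisfies $\alpha(k)\ge c\,e^{-Ck^2}$ for some $c,C>0$. The datum is almost
surely smooth, and the solution is global. Agafontsev and Zakharov \cite{AZ}
found numerically that, once the instability has developed, $|q|$ has the
Rayleigh distribution, as if the field were a sum of many independent linear
waves, although it is strongly nonlinear. Our main theorem proves this law
for time averages.

\begin{Tm}\label{main}
For all $L,\ve>0$ there is almost surely a compactly supported probability
measure $\mu$ on $\BC$ such that the solution of $(\ref{nls})$,
$(\ref{noise})$ satisfies
\begin{equation}\label{timeav}
\lim_{T\to\infty}\frac1T\int_0^TF\big(q(x,t)\big)\,dt=\int F\,d\mu
\end{equation}
for every $x$ and every continuous $F$. Now let
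\begin{equation}\label{regime}
L\to\infty,\qquad \ve\sqrt{\log L}\to0,\qquad L^{-1}\log\ve\to0 .
\end{equation}
Then, for every continuous $F$ of polynomial growth,
\[
\int F\,d\mu\ \longrightarrow\ \frac1\pi\int_\BC F(w)\,e^{-|w|^2}\,d^2w
\quad\mbox{in probability}.
\]
\end{Tm}

In particular the time average of $|q|^{2n}$ tends to $n!$, and the fraction
of time during which $|q|^2>I$ tends to $e^{-I}$. The conditions
(\ref{regime}) say that the noise is uniformly small, but not exponentially
small in $L$.

The proof uses the skew selfadjoint canonical system
\begin{equation}\label{sys}
\psi_x=A\psi,\quad A=-izJ+Q_q,\quad
J=\begin{bmatrix}1&0\\0&-1\end{bmatrix},\quad
Q_q=\begin{bmatrix}0&q\\-\overline q&0\end{bmatrix}.
\end{equation}
Let $W(x,z)$ be its fundamental solution, $W(0,z)=I$, and put
\[
M(z)=W(L,z),\qquad \Delta=\tr M,\qquad D=\Delta^2-4 .
\]
There is a unique formal series $G(z)=J+\sum_{j\ge1}G_jz^{-j}$, with
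coefficients polynomial in $q,\overline q$ and their derivatives, such that
$G_x=[A,G]$ and $G^2=I$. Denote the polynomial part of a series by
$(\cdot)_+$. The zero curvature equations
\begin{equation}\label{zc}
\pa_bA=\pa_xV_b+[V_b,A],\qquad V_b=-i(z^bG)_+,\qquad b=0,1,2,\ldots,
\end{equation}
define the vector fields $\pa_b$ of the NLS hierarchy. We have
$\pa_0q=-2iq$ and $\pa_1q=q_x$, and (\ref{nls}) reads $q_t=2\pa_2q$. Our basic
object is the scalar series
\begin{equation}\label{g}
g(z)=fG(z)e=1+\frac{i\re q}{z}+\cdots,\qquad
f=\tfrac12[\,1\ \ {-1}\,],\quad e=[\,1\ \ 1\,]^T .
\end{equation}
It is the expansion at infinity of
$(1-\varphi_1)(1-\varphi_2)/(1-\varphi_1\varphi_2)$, where $\varphi_1$ and
$\varphi_2$ are the Weyl functions of (\ref{sys}) on the two half lines.

\begin{Dn}
An \emph{equilibrium} is a compact set $\CT\subset C^\infty(\BR/L\BZ)$ of
potentials with a common function $\Delta$, together with a probability
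measure $\nu$ on $\CT$, such that the fields $\pa_b$ generate commuting
continuous flows on $\CT$ preserving $\nu$, and the flow of $\pa_2$ is
ergodic.
\end{Dn}

We write $\la\cdot\ra$ for the mean with respect to $\nu$, local expressions
being evaluated at $x=0$. The next theorem reduces all moments of $g$ to one
function of two variables.

\begin{Tm}\label{det}
For an equilibrium put
$K(z,\ze)=(z-\ze)^{-1}\la g(\ze)/g(z)\ra$. Then for every $n$
\begin{equation}\label{detf}
\Big\la\prod_{j=1}^n\frac{g(\ze_j)}{g(z_j)}\Big\ra\,
\det\Big[\frac1{z_i-\ze_j}\Big]_{i,j=1}^n
=\det\big[K(z_i,\ze_j)\big]_{i,j=1}^n ,
\end{equation}
as an identity of formal series after multiplication by
$\prod_{i,j}(z_i-\ze_j)$.
\end{Tm}

Let $\ka(z)=\sqrt{z^2+1}$ be the conformal map of
$\Pi=\BC_+\setminus(0,i]$ onto the upper half plane $\BC_+$ with
$\ka(z)\sim z$ at infinity. For small $h>0$ put
\[
Z_h=\{z:\ |z|\le3,\ \im z\ge h,\ |z-i|\ge h\}.
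\]
The following result is deterministic.

\begin{Tm}\label{limit}
Let $q_L$ be smooth $L$-periodic potentials, where $L\to\infty$ along a
sequence, such that

{\rm(i)} $\|q_L-1\|_\infty\to0$, and $\sup_L\|q_L\|_{C^m}<\infty$ for each $m$;

{\rm(ii)} for all $h,\delta>0$ and all large $L$ we have
\begin{equation}\label{trans}
|D(z)|+|D'(z)|\ge e^{-\delta L},\qquad z\in Z_h .
\end{equation}
Let $(\CT_L,\nu_L)$ be equilibria with $q_L\in\CT_L$. Then, coefficient by
coefficient,
\begin{equation}\label{wick}
\Big\la\prod_{j=1}^ng(\ze_j)\Big\ra\longrightarrow
\prod_{j=1}^n\ka'(\ze_j)\prod_{i<j}
\frac{\ka(\ze_i)-\ka(\ze_j)}{\ze_i-\ze_j},
\end{equation}
and the law of $q(0)$ under $\nu_L$ tends, with all its moments, to the
standard complex Gaussian law.
\end{Tm}

Two propositions show that Theorem \ref{limit} applies to the random datum.

\begin{Pn}\label{erg}
Fix $L,\ve>0$. Almost surely the closure of the NLS orbit of $(\ref{noise})$
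is a torus on which the flow is uniquely ergodic. With its Haar measure this
torus is an equilibrium.
\end{Pn}

\begin{Pn}\label{prob}
Assume $(\ref{regime})$. Then $\|q_0-1\|_{C^m}\to0$ in probability for each
$m$, and for all $h,\delta>0$ the probability of $(\ref{trans})$ tends to one.
\end{Pn}

The statistics of random solutions of integrable equations is known as
integrable turbulence \cite{Z}, and the law of \cite{AZ} is one of its basic
observations. In \cite{AZ} the noise has random phases and the averages are
over space and realizations. The same statistics was reproduced numerically in
\cite{Ge} by bound states of many solitons with random phases. The closest
analytic result known to us is that of Congy, El, Roberti, Tovbis, Randoux and
Suret \cite{Co}. Using the spectral theory of soliton gases \cite{ET,TW}, they
obtain the value $2$ for the normalized fourth moment. This concerns one
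moment, and the description of the solution by a soliton gas is assumed. For
the Cauchy problem itself, Biondini and Mantzavinos \cite{BM} describe
localized perturbations of the plane wave, and Grinevich and Santini \cite{GS}
describe the recurrence of finitely many unstable modes. The maximal peaks of
random multisolitons are studied in \cite{GMM}. We know of no earlier proof of
the Rayleigh law. We do not treat a fixed $\ve$ on the whole line, nor the
rate at which equilibrium is approached in time.

Our method shares some features with the approach of Kaashoek and Sakhnovich \cite{KS} to the
Heisenberg magnet. There a solution is encoded in the Weyl function of a skew
selfadjoint system, the zero curvature equation gives the evolution of this
function, and the analysis rests on transfer matrices that are unitary for real
$z$. In \cite{KS} the Weyl functions are rational and are computed explicitly.
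Here we compute their mean values instead, and unitarity supplies the boundary
condition for a maximum principle.

Other ingredients also have a history. Averaged conservation laws were
expressed through abelian differentials in \cite{FFM}. Conservation laws for
the reciprocal of a diagonal Green function are used in \cite{KV}. Determinant
formulas for averages over finite gap tori go back to \cite{BBS,Sm}, and a
physical derivation of the law of $|q|$ for the defocusing equation is given in
\cite{DV}. Identities of the form (\ref{detf}) are called Giambelli
compatibility in \cite{BOS}. We derive ours by the div--curl argument
\cite{Mu}. Proposition \ref{erg} relies on the Birkhoff coordinates of
\cite{KT,KLTZ}, and the genericity of simple spectrum is studied in \cite{KLT}.

Four sections follow. Section 1 collects preliminaries on the periodic system
(\ref{sys}). Theorem \ref{det} is proved in Section 2 and Theorem \ref{limit}
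in Section 3. In Section 4 we prove the two propositions and Theorem
\ref{main}, and we end with an example.

\section{Preliminaries from the periodic spectral theory}

The following algebraic facts can be found in \cite{Di,FT}. The matrices $G_j$
are Hermitian and traceless, and $G_1=iQ_q$. The fields $\pa_b$ commute. They
are the Hamiltonian vector fields of polynomial functionals conserved by
(\ref{nls}), and
\begin{equation}\label{lax}
\pa_bG=[V_b,G],\qquad \pa_bM=[V_b|_{x=0},M].
\end{equation}
For real $z$ the matrices $A$ and $V_b$ are skew Hermitian. If
$\Delta(z)\notin[-2,2]$, then $M(z)$ has eigenvectors $\psi_+$ and $\psi_-$
with eigenvalues of modulus greater and less than one, respectively. They are
the initial values of the two Weyl solutions. Define the matrix $\widehat G(z)$
by $\widehat G\psi_\pm=\pm\psi_\pm$. The next two lemmas are standard; we
include proofs because we need uniformity in $L$.

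\begin{La}\label{high}
Let $m\ge1$. There are $R$ and $C$, depending only on $m$ and a bound for
$\|q\|_{C^{m+1}}$, such that $\Delta(z)\notin[-2,2]$ when $|z|\ge R$ and
$\im z\ge C|z|^{-m}$. In every closed sector of $\BC_+$ the series $G(z)$ at
$x=0$ is the asymptotic expansion of $\widehat G(z)$, uniformly on bounded
subsets of $C^\infty$.
\end{La}
{\bf Proof.} Let $G_{11}$ be the upper left entry of $G$. The formal series
$T=(2+2G_{11})^{-1/2}(I+GJ)$ satisfies $GT=TJ$ and
$T(\overline z)^*T(z)=I$. Hence $T^{-1}(AT-T_x)$ is diagonal and equals $-izJ$
plus a series in $z^{-1}$ with imaginary coefficients. Truncate $T$ after the
term $z^{-m}$ and put $\psi=T\chi$. Then
\[
\chi_x=\big(B+O(|z|^{-m})\big)\chi,
\]
where $B$ is diagonal with Hermitian part $\im z\,(J+O(|z|^{-2}))$. For the
indicated $z$ the form $|\chi_1|^2-|\chi_2|^2$ is strictly increasing in $x$,
so $M(z)$ has no eigenvalue of modulus one. Moreover, the cone
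$|\chi_2|\le C'|z|^{-m}(\im z)^{-1}|\chi_1|$ is forward invariant, and
therefore contains the growing Floquet solution. The symmetric statement holds
for the decaying one. Since $m$ is arbitrary, the expansion follows. $\Box$

\begin{La}\label{low}
Let $L\to\infty$ and $\|q-1\|_\infty\to0$.

{\rm(a)} On each compact subset of $\Pi$ we eventually have
$\Delta\notin[-2,2]$, and $L^{-1}\log|D|\to2\im\ka$ uniformly.

{\rm(b)} For each $\delta>0$ there are a convex compact neighbourhood $\CN$ of
$[0,i]$ and a constant $C$ such that eventually
$\|W(x,z)W(x',z)^{-1}\|\le Ce^{\delta|x-x'|}$ for $z\in\CN$ and all $x,x'$.
\end{La}
{\bf Proof.} For $q=1$ the matrix $A$ is a constant $A_0(z)$ with eigenvalues
$\mp i\ka$. In its eigenbasis the system reads $\chi_x=(-i\ka J+o(1))\chi$.
The cone argument gives an eigenvalue $\lambda$ of $M$ with
$|\lambda|=e^{L(\im\ka+o(1))}$. As $D=(\lambda-\lambda^{-1})^2$, we get (a).
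For $z\in[0,i]$ we have $\|e^{xA_0}\|\le1+C|x|$. Fix $\ell$ with
$1+C\ell<e^{\delta\ell}$. By continuity, transfer matrices over intervals of
length $\ell$ have norm at most $e^{\delta\ell}$ when $z$ is near $[0,i]$ and
$q$ is near $1$. This gives (b). $\Box$

\medskip
Let $H^m=H^m(\BR/L\BZ)$. A connected open set $\CW\subset L^2$ will be called a
\emph{Birkhoff domain} if it has the following three properties. First, with
each $q$ it contains the connected component of $q$ in the set of potentials
with the same $\Delta$. Second, there is a real analytic canonical
diffeomorphism $q\mapsto(\xi_n)_{n\in\BZ}$ of $\CW$ onto an open subset of
$\ell^2$, which for each integer $m\geq0$ restricts to a real analytic
diffeomorphism of $\CW\cap H^m$ onto an open subset of the corresponding
weighted $\ell^2$ space. Third, on $\CW\cap H^1$ the Hamiltonian
$\int(|q_x|^2-|q|^4)dx$ depends only on the actions $I_n=|\xi_n|^2$. In a
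Birkhoff domain equation (\ref{nls}) reads $\dot\xi_n=-i\omega_n\xi_n$, with
real analytic frequencies $\omega_n$ that depend only on the actions. We use two
known results.

\medskip\noindent
(B1) \emph{If all zeros of $D$ are simple, then $q$ lies in a Birkhoff domain}
\cite{KT}.

\medskip\noindent
(B2) \emph{A small ball around $0$ in $L^2$ is a Birkhoff domain} \cite{KLTZ}.
\emph{In it, by the Birkhoff normal form} \cite{KP,GK},
\begin{equation}\label{bnf}
\omega_n=k_n^2-L^{-1}\Big(4\sum_jI_j-2I_n\Big)+
\mbox{\emph{terms of higher order in the actions}}.
\end{equation}

\section{The determinant formula}

Define differential polynomials $\Om_{ab}$ by
\begin{equation}\label{Om}
\Om(z,\ze)=\frac{g(\ze)-g(z)}{(z-\ze)\,g(z)}
=\sum_{a,b\ge0}\Om_{ab}\,z^{-a-1}\ze^{-b-1}.
\end{equation}
Thus $K(z,\ze)=(z-\ze)^{-1}+\la\Om(z,\ze)\ra$. Taking the coefficient of
$\ze^{-b-1}$ in (\ref{Om}) we obtain
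\begin{equation}\label{row}
\frac{(z^bg)_+}{g}=z^b-\sum_{a\ge0}\Om_{ab}\,z^{-a-1}.
\end{equation}
A sequence $(\theta_b)_{b\ge0}$ of differential polynomials is called
\emph{closed} if $\pa_c\theta_b=\pa_b\theta_c$ for all $b,c$.

\begin{La}\label{closed}
For each $a$ the sequence $(\Om_{ab})_{b\ge0}$ is closed.
\end{La}
{\bf Proof.} Put $\pa_{[\ze]}=\sum_b\ze^{-b-1}\pa_b$. The first equation in
(\ref{lax}) is equivalent to
\[
\pa_{[\ze]}G(z)=i\,\frac{[G(\ze),G(z)]}{z-\ze}.
\]
Let $\widetilde g=\frac12e^TGe$ and $r=\widetilde g/g$. Since $G$ is traceless,
\[
f[G(\ze),G(z)]e=2\big(g(\ze)\widetilde g(z)-\widetilde g(\ze)g(z)\big).
\]
Hence $\pa_{[\ze]}\log g(z)=2i\,g(\ze)\,r[z,\ze]$, where square brackets after
a function denote its divided differences. It follows that
\[
\pa_{[\ze']}\Om(z,\ze)
=2i\,\frac{g(\ze)g(\ze')}{g(z)}\cdot\frac{r[\ze,\ze']-r[z,\ze']}{z-\ze}
=-2i\,\frac{g(\ze)g(\ze')}{g(z)}\,r[z,\ze,\ze'].
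\]
The right hand side is symmetric in $\ze$ and $\ze'$. $\Box$

\begin{La}\label{divcurl}
For an equilibrium, closed sequences $\theta^1,\ldots,\theta^n$ and any indices
$b_1,\ldots,b_n$ we have
$\la\det[\theta^i_{b_j}]\ra=\det[\la\theta^i_{b_j}\ra]$.
\end{La}
{\bf Proof.} Let $C_j$ be the cofactors of the first row. As the other rows
are closed, $\sum_j\pa_{b_j}C_j=0$. Let $\phi_t$ be the flow of $\pa_2$, and
put $F=\int_0^T(1-t/T)\,\theta^1_2\circ\phi_t\,dt$. The flows commute and
$\pa_b\theta_2^1=\pa_2\theta_b^1$, so an integration by parts gives
\[
\pa_bF=\frac1T\int_0^T\theta^1_b\circ\phi_t\,dt-\theta_b^1 .
\]
By the invariance of $\nu$,
$\sum_j\la C_j\pa_{b_j}F\ra=-\la F\sum_j\pa_{b_j}C_j\ra=0$. Thus the mean of
the determinant does not change if the first row is replaced by its time
average. Letting $T\to\infty$ and using ergodicity, we may replace it by its
mean. A constant sequence is closed, so the other rows can be treated in turn.
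$\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{det}.} By multilinearity,
\[
\prod_{j}\frac{g(\ze_j)}{g(z_j)}\,\det\Big[\frac1{z_i-\ze_j}\Big]
=\det\Big[\frac1{z_i-\ze_j}+\Om(z_i,\ze_j)\Big].
\]
The right hand side is a linear combination of minors of the matrix
$[\Om(z_i,\ze_j)]$, with coefficients independent of $q$. Each coefficient of
the series for such a minor has the form $\det[\Om_{a_ib_j}]$. By Lemmas
\ref{closed} and \ref{divcurl}, taking the mean amounts to replacing $\Om$ by
$\la\Om\ra$. $\Box$

\section{Weyl solutions: growth rates and the Gaussian limit}

In this section we compute the limit of $K$ and prove Theorem \ref{limit}.
Consider an equilibrium. Let $\im z>0$ and $D(z)\ne0$, let $\lambda$ be a root
of $\lambda+\lambda^{-1}=\Delta(z)$, and let $\psi=\psi(q)$ be a corresponding
eigenvector of $M(z)$. Put
\[
\ga_b(z,\lambda)=\Big\la\re\frac{\psi^*V_b(z)\psi}{|\psi|^2}\Big\ra .
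\]
When $\Delta(z)\notin[-2,2]$ we write $\ga_b(z)$ for the value with
$|\lambda|>1$.

\begin{La}\label{growth}
{\rm(a)} The function $\ga_b$ is locally harmonic in $z$, and
$\ga_b(z,\lambda^{-1})=-\ga_b(z,\lambda)$.

{\rm(b)} We have $\ga_0=0$ and $|\ga_b|\le C_\CT\im z\,(1+|z|)^{b-1}$. The
function $|\ga_b|$ of $z$ extends to a subharmonic function on $\BC_+$.

{\rm(c)} In every closed sector of $\BC_+$, as $z\to\infty$,
\begin{equation}\label{asym}
\ga_b(z)\sim\im\Big(z^b-\sum_{a\ge0}\la\Om_{ab}\ra z^{-a-1}\Big).
\end{equation}
\end{La}
{\bf Proof.} Let $\phi$ be the time one map of $\pa_b$, and let $U(q,z)$ be the
transfer matrix of $\psi_t=V_b\psi$ along this flow at $x=0$. It is entire in
$z$, and $\det U=1$. By (\ref{lax}), $U\psi(q)$ is an eigenvector for $\phi q$
with the same $\lambda$. By the invariance of $\nu$,
\begin{equation}\label{logU}
\ga_b(z,\lambda)=\big\la\log\big(|U\psi|/|\psi|\big)\big\ra .
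\end{equation}
Locally $\psi$ can be chosen holomorphic in $z$. The Laplacian
$k(q,z)=\nabla_z^2\log|\psi|$ does not depend on this choice and is continuous
in $q$. Hence $\nabla^2\ga_b=\la k(\phi q,z)-k(q,z)\ra=0$. Let $\psi'$
correspond to $\lambda^{-1}$, and let
$d(q)=\log\big(|\det[\psi\ \psi']|/|\psi||\psi'|\big)$. Since $\det U=1$,
\[
\ga_b(z,\lambda)+\ga_b(z,\lambda^{-1})=\la d(q)-d(\phi q)\ra=0 .
\]
This proves (a). The Hermitian part of $V_b$ is
$\sum_{j\le b}G_j\im z^{b-j}$, which gives the bounds in (b). By (a),
$|\ga_b|$ is single valued and subharmonic away from the zeros of $D$. It is
bounded near these points, so they are removable.

For large $z$ in a sector, $f\psi_\pm\ne0$ on $\CT$ by Lemma \ref{high}. The
function $\log(|f\psi_\pm|/|\psi_\pm|)$ is then continuous on $\CT$, so in
(\ref{logU}) we may replace $|U\psi|/|\psi|$ by $|fU\psi|/|f\psi|$. Together
with (a) this gives
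\[
2\ga_b(z)=\Big\la\re\Big(\frac{fV_b\psi_+}{f\psi_+}
-\frac{fV_b\psi_-}{f\psi_-}\Big)\Big\ra
=2\Big\la\re\frac{fV_be}{f\widehat Ge}\Big\ra .
\]
For the last equality expand $e$ in the basis $\psi_\pm$ and use $fe=0$. Now
$fV_be=-i(z^bg)_+$, and (c) follows from Lemma \ref{high} and (\ref{row}).
$\Box$

\medskip
The limit of $K$ will be
\begin{equation}\label{Kinf}
K^\infty(z,\ze)=\frac{\ka'(\ze)}{\ka(z)-\ka(\ze)}
=\frac1{z-\ze}+\sum_{a,b\ge0}\Om^\infty_{ab}z^{-a-1}\ze^{-b-1}.
\end{equation}
Expanding (\ref{Kinf}) for $|\ze|\gg|z|$ we see that
\begin{equation}\label{faber}
\Phi_b(z):=z^b-\sum_{a\ge0}\Om^\infty_{ab}z^{-a-1}
\end{equation}
is a polynomial in $\ka(z)$ with real coefficients, and $\Phi_0=1$. In
particular $\im\Phi_b$ vanishes on the boundary of $\Pi$.

\medskip\noindent
{\bf Proof of Theorem \ref{limit}.} We first show that
\begin{equation}\label{conv}
\la\Om_{ab}\ra\to\Om^\infty_{ab}\qquad(a,b\ge0).
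\end{equation}
For $b=0$ both sides vanish, by (\ref{asym}) and $\ga_0=0$. Fix $b\ge1$. The
constants below do not depend on $L$.

\smallskip
\emph{Step 1: a uniform bound.} Let $S$ be the smallest constant for which
$|\ga_b|\le S\im z\,(1+|z|)^{b-1}$ on $\BC_+$. It is finite by Lemma
\ref{growth}. Apply Lemma \ref{high} to $q_L$ with $m=b$, and let
$\CD=\{|z|>R,\ \im z>C|z|^{-b}\}$. On $\BC_+\setminus\CD$ the weight
$\im z\,(1+|z|)^{b-1}$ is bounded. The function $\ga_b-\im z^b$ is harmonic in
$\CD$, grows at most polynomially, and is bounded by $C(S+1)$ on $\pa\CD$. By
(\ref{asym}) it is bounded in each closed sector. The Phragm\'en--Lindel\"of
principle, applied in two narrow angles along the real axis, shows that it is
bounded in $\CD$. Hence it is bounded there by $C(S+1)$. So
\[
|\ga_b|\le|z|^b+C(S+1)\quad\mbox{on }\BC_+ .
\]
Given $z$, consider the half disc with centre $0$ and radius
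$\rho=B(1+|z|)$, where $B\ge2$. The function $|\ga_b|$ is subharmonic and
vanishes on the diameter, and the harmonic measure of the arc at $z$ is at most
$C\im z/\rho$. Therefore $S\le CB^{b-1}+C(S+1)/B$. Taking $B$ large we obtain
\begin{equation}\label{unif}
|\ga_b|\le C\im z\,(1+|z|)^{b-1},\qquad |\ga_b-\im z^b|\le C,
\end{equation}
the second bound holding wherever $\Delta\notin[-2,2]$.

\smallskip
\emph{Step 2: the limit of $\ga_b$.} Fix $h,\delta>0$ and let $L$ be large. We
claim that
\begin{equation}\label{dip}
|\ga_b|\le Ce^{-\delta L}\quad\mbox{at each }z_0\in Z_h\mbox{ with }
|D(z_0)|\le e^{-6\delta L}.
\end{equation}
By Lemma \ref{low}(a) such a point is close to $[0,i]$. By Lemma \ref{low}(b)
and Cauchy's estimate, $|D''|\le e^{\delta L}$ in a disc of fixed radius around
it. By (\ref{trans}), $|D'(z_0)|\ge\frac12e^{-\delta L}$. Hence in the disc
$|z-z_0|<e^{-3\delta L}$ the function $D$ has exactly one zero $E$, this zero is
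simple, and $|E-z_0|\le4e^{-5\delta L}$. The two roots $\lambda$ are
interchanged when $z$ goes around $E$. By Lemma \ref{growth}(a) and
(\ref{unif}), $\ga_b$ is thus an odd bounded harmonic function of
$\sqrt{z-E}$ for $|z-E|<\frac12e^{-3\delta L}$. It vanishes at $E$, and the
interior gradient estimate gives (\ref{dip}).

On the part of $Z_h$ where $|D|>e^{-6\delta L}$ the function
$\Theta=L^{-1}\log|D|+6\delta$ is positive and harmonic. There we have
\begin{equation}\label{comp}
|\ga_b|\le C\Big(\Theta+e^{-\delta L}+h+\frac{\log(4/|z-i|)}{\log(4/h)}\Big),
\end{equation}
with $C$ independent of $h$ and $\delta$. By the maximum principle it suffices
to check this on the boundary. Where $|D|=e^{-6\delta L}$ use (\ref{dip}). On
$\im z=h$ and on $|z-i|=h$ use (\ref{unif}). On $|z|=3$ use (\ref{unif}) and
the inequality $\Theta\ge\im\ka\ge c\im z$, which follows from Lemma
\ref{low}(a).

By (\ref{unif}) and Lemma \ref{low}(a), every subsequence of the functions
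$\ga_b$ has a further subsequence converging locally uniformly in $\Pi$ to a
harmonic function $\ga$. In (\ref{comp}) let $L\to\infty$ and then
$\delta,h\to0$. We get $|\ga|\le C\im\ka$ for $|z|<3$. Together with
(\ref{unif}) this shows that $\ga-\im\Phi_b$ is a bounded harmonic function in
$\Pi$ with zero boundary values. It is therefore zero. So
\begin{equation}\label{u}
u:=\ga_b-\im\Phi_b\to0\quad\mbox{locally uniformly in }\Pi .
\end{equation}

\smallskip
\emph{Step 3: the coefficients.} Fix $a$ and put $k=a+1$, $m=k+b+1$. For small
$h>0$ let $\tau(z)=h(1+(\re z)^2)^{-m/2}$. By Lemma \ref{high} (with $m+1$) and
Lemma \ref{low}(a), for large $L$ the function $u$ is harmonic on the set
$\{|z|>3/2,\ \im z>\tau/2\}$. By (\ref{unif}) it is bounded there, and
$|u|\le C\im z\,(1+|z|)^{b-1}$. Take a smooth $\chi_0$ equal to $0$ on
$(-\infty,1]$ and to $1$ on $[2,\infty)$, and put
\[
v(z)=\chi_0(\im z/\tau)\,\chi_0(|z|/2)\,u(z).
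\]
The function $\nabla^2v$ is supported in the union of the layer
$\tau\le\im z\le2\tau$ and the half annulus $2\le|z|\le4$. In the layer,
interior estimates for $u$ give $|\nabla^2v|\le C(1+|z|)^{b-1}/\tau$, with $C$
independent of $h$. Outside the layer $\nabla^2v\to0$ uniformly, by (\ref{u}).
Since $v$ is bounded and vanishes on $\BR$,
\[
v(z)=\frac1{2\pi}\int_{\BC_+}\log\Big|\frac{z-w}{z-\overline w}\Big|\,
\nabla^2v(w)\,d^2w .
\]
For large $z$ in a closed sector and $w$ in the support of $\nabla^2v$,
\[
\log\Big|\frac{z-w}{z-\overline w}\Big|
=\sum_{j=1}^k\frac2j\,\im w^j\,\im z^{-j}
+O\big(\im w\,|w|^k\,|z|^{-k-1}\big),
\]
and the remainder is integrable against $|\nabla^2v|$ because $m>k+b$.
Comparing with (\ref{asym}) and (\ref{faber}) we find
\[
\big|\Om^\infty_{ab}-\la\Om_{ab}\ra\big|
=\frac1{\pi k}\Big|\int_{\BC_+}\im w^k\,\nabla^2v\,d^2w\Big|\le Ch+o(1).
\]
As $h$ is arbitrary, (\ref{conv}) is proved.

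\smallskip
\emph{Step 4: the moments.} Multiply (\ref{detf}) by
$\prod_{i,j}(z_i-\ze_j)$. By (\ref{conv}) the right hand side converges
coefficient by coefficient. On the left the mean is multiplied by a fixed
nonzero homogeneous polynomial. This multiplication is injective on each
homogeneous component, and these components are finite dimensional. So the mean
converges too. Cauchy's determinant formula, applied to the variables
$z_i,\ze_j$ and to the variables $\ka(z_i),\ka(\ze_j)$, gives the limit:
\[
\Big\la\prod_j\frac{g(\ze_j)}{g(z_j)}\Big\ra\longrightarrow
\prod_j\ka'(\ze_j)\,
\frac{\prod_{i<j}\ka[z_i,z_j]\,\ka[\ze_i,\ze_j]}{\prod_{i,j}\ka[z_i,\ze_j]} .
\]
Here $\ka[z,\ze]=1-\frac1{2z\ze}+\cdots$, and every nonconstant term contains
both $z^{-1}$ and $\ze^{-1}$. Taking the constant term in $z_1,\ldots,z_n$ we
obtain (\ref{wick}).

Now compare the coefficients of $(\ze_1\cdots\ze_n)^{-1}$ in (\ref{wick}). On
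the left we have $\la(i\re q)^n\ra$. On the right
$\ka'(\ze)=1+O(\ze^{-2})$, so each partition of $\{1,\ldots,n\}$ into pairs
contributes $(-\frac12)^{n/2}$, and nothing else contributes. Hence
\[
\la(\re q)^{2n}\ra\to2^{-n}(2n-1)!! .
\]
The measure $\nu_L$ is invariant under the flow of $\pa_0$, which rotates the
phase of $q$. Therefore $\la q^j\overline q^{\,k}\ra=0$ for $j\ne k$, and
$\la(\re q)^{2n}\ra=4^{-n}\binom{2n}{n}\la|q|^{2n}\ra$. It follows that
$\la|q|^{2n}\ra\to n!$. The Gaussian law is determined by its moments, and the
theorem is proved. $\Box$

\section{Modulational instability induced by noise}

Put $N(z)=M(z)-\frac12\Delta(z)I$, so that $\det N=-D/4$. When $q$ is varied
in the direction $v$ we have
\begin{equation}\label{var}
d_vM=M\int_0^LW^{-1}Q_vW\,dx,\qquad
d_v\Delta=\int_0^L\tr\big(WNW^{-1}Q_v\big)dx .
\end{equation}
For any matrix $X$ independent of $x$, the function $Y=WXW^{-1}$ solves
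$Y_x=[A,Y]$. A functional $v\mapsto\re\int\tr(YQ_v)dx$ vanishes if and only if
$Y-Y^*$ is diagonal for all $x$. The next lemma describes when this happens.

\begin{La}\label{rank}
Let $q\in H^1$, $z_0\notin\BR$ and $l\ge0$. Let $Y_0\not\equiv0,\ldots,Y_l$ be
traceless matrix functions such that $Y=\sum_jY_j(x)(z-z_0)^j$ satisfies
$Y_x=[A,Y]$ modulo $(z-z_0)^{l+1}$. Assume that $Y_l-Y_l^*$ is diagonal for all
$x$. Then $q$ belongs to a fixed countable union of smooth finite dimensional
families. If $q\equiv1$, then $Y_0$ is a multiple of $A_0(z_0)$.
\end{La}
{\bf Proof.} The function $P=(z-z_0)^{-l-1}Y$ satisfies
\begin{equation}\label{P}
P_x=[A,P]+i[J,Y_l].
\end{equation}
Put $R(x,z)=P(x,z)-P(x,\overline z)^*=\sum_{k\ge1}R_kz^{-k}$. This is a nonzero
rational function of $z$. As $Y_l-Y_l^*$ commutes with $J$, we get
$R_x=[A,R]$. Let $R_k$ be the first coefficient that is not identically zero.
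The equation gives
\[
[J,R_k]=0,\qquad \pa_xR_k=[Q_q,R_k]-i[J,R_{k+1}].
\]
Hence $R_k=\rho J$ with a constant $\rho\ne0$, and $Q_q$ is the off-diagonal
part of $-iR_{k+1}/\rho$. Substituting this into (\ref{P}) we obtain a closed
polynomial system of ordinary differential equations for the $Y_j$. So $q$ is
determined by $l,k,z_0,\rho$ and the initial values $Y_j(0)$. This proves the
first statement.

Subtracting $\rho z^{-k}G$ from $R$ and repeating the argument, we see that for
smooth $q$ the series $R$ is a scalar multiple of $G$. If $q\equiv1$, then
$G=iA_0/\ka$, and so $[A_0,R]=0$. The leading term at the pole $z_0$ gives
$[A_0(z_0),Y_0]=0$. $\Box$

\medskip
Under the law of (\ref{noise}) the Fourier coefficients are independent and
have densities. Hence a finite dimensional family is a null set. We also use
the following consequence of Fubini's theorem. Let $F(q,y)$ be a $C^1$ map from
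an open subset of $H^1\times\BR^d$ to $\BR^{d'}$, where $d'>d$. Then the set of
$q$ for which, at some $y$, the map $F$ vanishes and $dF$ is onto, is null.
Indeed, locally there is a finite dimensional space of trigonometric
polynomials such that each slice of this set parallel to the space lies in the
projection of a manifold of smaller dimension. Applied to the derivatives of a
function, this shows in particular that a nonzero real analytic function on a
connected open subset of $H^1$ vanishes only on a null set.

\begin{La}\label{ray}
Almost surely, for every $s\in(0,1]$ all zeros of the function $D$ of the
potential $sq_0$ are simple.
\end{La}
{\bf Proof.} Almost surely no potential $sq_0$ is zero or belongs to the
families of Lemma \ref{rank}. Suppose that for such a potential $z_0$ is a zero
of $D$ of multiplicity $j\ge2$. There are three cases.

If $z_0$ is real, then $M(z_0)\in SU(2)$, so $M(z_0)=\pm I$. These are three
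real equations. Their differentials in $q$ are independent. Otherwise, by
(\ref{var}), some nonzero skew Hermitian traceless solution of $Y_x=[A,Y]$
would be diagonal, and this forces $q=0$.

If $z_0\notin\BR$ and $M(z_0)=\pm I$, we have six real equations. They are
independent by (\ref{var}) and Lemma \ref{rank} with $l=0$.

If $z_0\notin\BR$ and $N(z_0)\ne0$, consider the four real equations
\[
(\Delta\mp2)^{(j-2)}(z_0)=0,\qquad \Delta^{(j-1)}(z_0)=0 .
\]
The differential in $q$ of the first has real rank two, by (\ref{var}) and
Lemma \ref{rank} with $l=j-2$. The derivative in $z$ of the first is zero, and
that of the second is not. So the four equations are independent.

In each case there are more equations than real parameters $(s,z_0)$. Hence the
corresponding data $q_0$ form a null set. $\Box$

\medskip\noindent
{\bf Proof of Proposition \ref{erg}.} Call a Birkhoff domain \emph{good} if no
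combination $\sum l_n\omega_n$, with finitely many integers $l_n$ not all zero,
vanishes identically. Call a point of $\CW\cap H^1$ \emph{nonresonant} if all
$\xi_n$ and all these combinations are nonzero at it. The sets $\CW\cap H^m$
are connected. So, by analyticity, in a good domain the nonresonant points have
full measure and are dense in each $\CW\cap H^m$, $m\ge1$. The closure of a
nonresonant orbit is the torus on which all $I_n$ are fixed, and by Weyl's
theorem the flow on it is uniquely ergodic.

The ball in (B2) is good. Indeed, by (\ref{bnf}) an identity
$\sum l_n\omega_n\equiv0$ gives $l_j=2\sum_nl_n$ for all $j$. Taking $j$ large
we get $\sum_nl_n=0$, and then all $l_j=0$.

Next, if a Birkhoff domain $\CW'$ meets a good domain $\CW$, then it is good.
Suppose that $\sum l_n\omega'_n\equiv0$ in $\CW'$, with $l_j\ne0$. Let $F$ be
the product of the factors $(\xi_n')^{l_n}$, $l_n>0$, and
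$(\overline{\xi_n'})^{-l_n}$, $l_n<0$. Both $F$ and $I_j'$ are conserved by
(\ref{nls}). The set $\CW\cap\CW'$ contains the closures of its orbits, so these
two functions are constant on the nonresonant tori of $\CW$ in this set. Hence
their Poisson bracket vanishes on a dense subset of $\CW\cap\CW'$. But it
equals $\pm il_jF$, a contradiction.

By Lemma \ref{ray}, (B1) and (B2), almost surely the segment from $0$ to $q_0$
is covered by a finite chain of overlapping Birkhoff domains that starts with
the ball. So $q_0$ lies in a good domain. The union of the good domains is
covered by countably many of them. Therefore $q_0$ is almost surely a
nonresonant point of a good domain $\CW$.

Let $\CT$ be its torus. Since $q_0$ is smooth, $\CT$ is compact in every $H^m$.
The Hamiltonian of $\pa_b$ is analytic on $H^m$ for large $m$ and is conserved
by (\ref{nls}). It is thus constant on the nonresonant tori, and by density it
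depends only on the actions. So $\pa_b$ generates on $\CT$ a rotation with
constant frequencies. These rotations commute and preserve the Haar measure.
$\Box$

\medskip\noindent
{\bf Proof of Proposition \ref{prob}.} Each derivative of $(q_0-1)/\ve$ is a
stationary Gaussian process whose variance is bounded uniformly in $L$. By the
Sobolev inequality on unit intervals and a union bound,
$\|q_0-1\|_{C^m}\le C_m\ve\sqrt{\log L}$ with probability tending to one. This
proves the first statement. Choose $\vartheta=\vartheta_L\to0$ such that
$\|q_0-1\|_\infty\le\vartheta$ with probability tending to one. From now on we
consider only potentials with this bound.

\smallskip
\emph{Step 1: a space of perturbations.} Let $\CE$ be the real space, of
dimension $24$, of the functions $v(x)=p(x)e^{-\beta x^2}$, where $p$ is a
complex polynomial of degree at most $11$. We let $v$ act on potentials by
adding its $L$-periodization $v_L$. Fix $\beta>0$ so small that
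$\widehat v/\alpha$ decays rapidly. Then
$L^{-1}\sum_n|\widehat v(k_n)|^2\alpha(k_n)^{-2}\le C|v|^2$. Projecting the
Gaussian vector $(\eta_n)$ on the corresponding subspace of $\ell^2$, we can
write $q_0=\widetilde q+v_L$, where $v\in\CE$ is independent of $\widetilde q$
and has density at most $C\ve^{-24}=e^{o(L)}$. For fixed $\widetilde q$ the set
\[
B=\{v\in\CE:\ \|\widetilde q+v_L-1\|_\infty\le\vartheta\}
\]
is convex and has diameter at most one. It suffices to show that the set of
$v\in B$ for which (\ref{trans}) fails has volume at most $e^{-cL}$, with
$c>0$ independent of $\widetilde q$.

Put $\rho=e^{-\delta L}$ and $\Lambda=\rho^{-1/500}$. By Lemma \ref{low}(b) and
Duhamel's formula, there is a neighbourhood $\CN$ of $[0,i]$ such that for
large $L$ the derivatives of $M$, $N$ and $\Delta$ in $(v,z)$ of order at most
three are bounded by $\Lambda$ on $B\times\CN$. By Lemma \ref{low}(a) we need
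only consider $z\in Z_h\cap\CN$.

\smallskip
\emph{Step 2: the rank.} Let $z_0\in Z_h$. Any pair $(Y_0,Y_1)$ of traceless
matrices is the initial value of a solution of the equation in Lemma
\ref{rank}, with $l=1$. Define a functional $\CL(Y_0,Y_1)$ on $\CE$ by
\[
v\mapsto\re\int_\BR\tr\big(Y_1(x)Q_v(x)\big)dx .
\]
The solutions grow at most exponentially, so $\CL$ depends continuously on
$z_0$ and on $q\in L^\infty(\BR)$.

Let $q\equiv1$ and $\CL(Y_0,Y_1)=0$. Each real linear function of $Y_1(x)$
solves a linear equation of order $12$ with constant coefficients. If it is
orthogonal to $x^je^{-\beta x^2}$ for $j\le11$, then its convolution with
$e^{-\beta x^2}$ solves the same equation with zero initial data. The
convolution then vanishes, and so does the function. Hence $Y_1-Y_1^*$ is
diagonal for all $x$. If $Y_0\ne0$, Lemma \ref{rank} shows that $Y_0$ is a
multiple of $A_0(z_0)$, so it is not nilpotent, since $z_0\ne i$. If $Y_0=0$,
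the same lemma with $l=0$ gives $Y_1=c_1A_0(z_0)$, and the condition on
$Y_1-Y_1^*$ means that $\re c_1=0$. Consequently, for $q\equiv1$ the map $\CL$
has rank at least three on every real subspace of dimension at least four all
of whose elements have nilpotent $Y_0$.

Denote by $\sigma(\cdot)$ the third largest singular value of a real linear
map. We claim that there is $c>0$ such that, for large $L$, $v\in B$ and
$z\in Z_h\cap\CN$,
\begin{align}
\sigma(d_vN)&\ge c &&\mbox{if }\ \|M\mp I\|\le c,\label{s1}\\
\sigma\big(d_v(\Delta,\Delta')\big)&\ge c\,\|N\|^2/\Lambda
&&\mbox{if }\ |\det N|\le c\,\|N\|^2.\label{s2}
\end{align}
If not, there is a sequence of counterexamples with $c\to0$ and $L\to\infty$,
along which $q\to1$ uniformly and $z\to z_0\in Z_h$. Since
$W(x+L)=W(x)M$, formula (\ref{var}) can be written as
\[
d_vM=M\int_0^{L/2}W^{-1}Q_{v_L}W\,dx+\int_{-L/2}^0W^{-1}Q_{v_L}W\,dx\;M .
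\]
In the case (\ref{s1}) we have $M\to\pm I$, and the adjoint of $d_vN$ tends, up
to sign, to $\CL(0,\cdot)$ with $q\equiv1$. This map has rank at least three, a
contradiction. In the case (\ref{s2}), the periodicity of $WNW^{-1}$ and
(\ref{var}) give
\[
\re\,d_v(c_0\Delta+c_1\Delta')=\CL(c_1N,\ c_0N+c_1N')(v),
\qquad c_0,c_1\in\BC .
\]
As $\|N\|,\|N'\|\le\Lambda$, the pair on the right has norm at least a constant
times $(|c_0|+|c_1|)\|N\|^2/\Lambda$. These pairs form a real subspace of
dimension four. Along a subsequence the subspaces converge, and $N/\|N\|$ tends
to a nilpotent matrix. So $\CL$ has rank at least three on the limit subspace,
and we again have a contradiction.

\smallskip
\emph{Step 3: the volume.} If a map $F$ on $B$ has second derivatives bounded
by $C\Lambda$, and $0<\sigma_0\le\Lambda$, then
\begin{equation}\label{vol}
\operatorname{vol}\{v\in B:\ |F|\le r,\ \sigma(dF)\ge\sigma_0\}
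\le C\big(\Lambda r/\sigma_0^2\big)^3 .
\end{equation}
To see this, cover $B$ by $O(r_0^{-24})$ balls of radius
$r_0=c\sigma_0/\Lambda$. If a ball meets the set, then there is a three
dimensional subspace such that $|F(v)-F(v')|\ge\frac12\sigma_0|v-v'|$ on each
parallel slice of its intersection with $B$. So the ball contributes at most
$C(r/\sigma_0)^3r_0^{21}$.

Suppose now that $|D|+|D'|<\rho$ at a point $z\in Z_h\cap\CN$. Then
$|\Delta\mp2|+|\Delta'|\le C\rho$ there.

If $\|N(z)\|\le\rho^{1/20}$, pass to the nearest point of a fixed
$\rho^{1/20}$-net in $Z_h\cap\CN$ with $O(\rho^{-1/10})$ points. At that point
$\|N\|$ and $\|M\mp I\|$ are $O(\Lambda\rho^{1/20})$. By (\ref{s1}) and
(\ref{vol}) with $F=N$, the corresponding $v$ fill a volume of at most
\[
C\rho^{-1/10}\big(\Lambda^2\rho^{1/20}\big)^3=C\Lambda^6\rho^{1/20}.
\]

If $\|N(z)\|>\rho^{1/20}$, pass to the nearest point of a fixed $\rho$-net with
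$O(\rho^{-2})$ points. At that point $F=(\Delta\mp2,\Delta')$ and $\det N$ are
$O(\Lambda\rho)$, while $\|N\|\ge\frac12\rho^{1/20}$. By (\ref{s2}) we may
take $\sigma_0=c\rho^{1/10}/\Lambda$ in (\ref{vol}). The volume is at most
\[
C\rho^{-2}\big(\Lambda^4\rho^{4/5}\big)^3=C\Lambda^{12}\rho^{2/5}.
\]
Both bounds are exponentially small in $L$. $\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{main}.} Let $(\CT,\nu)$ be the equilibrium of
Proposition \ref{erg}. By unique ergodicity, (\ref{timeav}) holds with $\mu$
the law of $q(x)$ under $\nu$. This law does not depend on $x$, because $\nu$
is invariant under the flow of $\pa_1$. Take any sequence $(L,\ve)$ satisfying
(\ref{regime}). By Proposition \ref{prob}, the Borel--Cantelli lemma and a
diagonal argument, it has a subsequence along which conditions (i) and (ii) of
Theorem \ref{limit} hold almost surely. Along this subsequence $\mu$ tends
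almost surely to the standard complex Gaussian law, with all its moments. This
implies the stated convergence in probability. $\Box$

\medskip
We close with an example which shows that condition (ii) in Theorem
\ref{limit} cannot be dropped.

\begin{Ee}
Let $q_L\equiv1$. The constants $e^{i\theta}$, with $\theta$ uniformly
distributed, form an equilibrium. Here $g(z)=(z+i\cos\theta)/\ka(z)$, and
\[
K(z,\ze)=\frac1{\ka(\ze)}\Big(\frac{\ka(z)}{z-\ze}-1\Big),\qquad
\ga_1=\im\ka,\qquad \ga_2=\im(z\ka).
\]
Condition {\rm(i)} holds, but $D=-4\sin^2L\ka$ has double zeros on $(0,i)$, and
$|q|\equiv1$. At the point $iy$ of the slit $|\ga_2|=y\sqrt{1-y^2}$. This is a
quarter of the linear growth rate of the unstable mode with wave number
$2\sqrt{1-y^2}$. With the noise $(\ref{noise})$ the double zeros split, and by
$(\ref{u})$ the function $\ga_2$ tends instead to $\im\Phi_2=\im z^2$, which
vanishes on the slit.
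\end{Ee}

\end{document}
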